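\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Abelian groups, Fermat hypersurfaces and Cremona groups]
{Extremal abelian groups in geometry of Fermat hypersurfaces and Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime power. We show that the Fermat hypersurface of degree $q$ in $\PP^q$ is, birationally, the only rationally connected variety of dimension $q-1$ with a faithful action of $(\Z/q)^q$. Hence this group is not contained in the Cremona group of rank $q-1$ if $q\ge 4$. We characterize the Fermat Calabi--Yau hypersurface of degree $q$ in a similar way, and we describe the equality case of the Koll\'ar--Zhuang bound in all dimensions.
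\end{abstract}

\maketitle

\section{Introduction}

The Fermat hypersurface
$$F^n_q=\{x_0^q+\cdots+x_{n+1}^q=0\}\subset\PP^{n+1}$$
has an abelian group of symmetries whose rank exceeds its dimension, namely the diagonal group $\mu_q^{n+2}/\mu_q\simeq(\Z/q)^{n+1}$. For a given degree, two dimensions stand out: $F_q^{q-2}$ is a Calabi--Yau manifold, and $F_q^{q-1}$ is the first Fano member of the series. For $q=4$ these are the Fermat quartic $K3$ surface and the Fermat quartic threefold.

After the work of Nikulin [Ni] and Mukai [Mu], it was found that an extremal finite group often determines the $K3$ surface on which it acts. This was shown by Kondo [Kn] for the group of largest order, by Oguiso and Zhang [OZ] for $\mathrm{PSL}(2,7)\times\mu_4$, by Keum, Oguiso and Zhang [KOZ] for $A_6.\mu_4$, and by Oguiso [Og] for the Fermat quartic. The finite groups acting on $K3$ surfaces are now classified [BH]. All of this depends on the Torelli theorem and on lattice theory. For Calabi--Yau threefolds these tools are missing, and one usually fixes a projective model in advance, as in [OY] for quintics.

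There is a parallel story for rationally connected varieties. Koll\'ar and Zhuang [KZ, Corollary 11] proved that if $(\Z/p)^r$ acts faithfully on such a variety of dimension $n$, then
\begin{equation}\label{KZ}
r\le pn/(p-1).
\end{equation}
The extremal actions on surfaces were described by Beauville [Be], and threefolds were first studied by Prokhorov [Pr1]. Building on [Lo1] and [LPZ], Loginov [Lo3] has recently classified the finite abelian groups acting on rationally connected threefolds. Exactly four of them, among which is $(\Z/4)^4$ [Lo2], do not embed in the Cremona group $\mathrm{Cr}_3(\C)$, and each of the four has a unique action. These proofs use the classification of terminal singularities of dimension three.

The purpose of this paper is to prove uniqueness theorems of both kinds in unbounded dimension (Theorems \ref{RC}, \ref{CY} and Corollary \ref{Cr}). Throughout, we work over $\C$, $p$ is a prime and $q>1$ is a power of $p$.

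We first show that a rationally connected variety of dimension $q-1$ with a faithful action of $(\Z/q)^q$ is equivariantly birational to $F_q^{q-1}$. More generally, we describe the extremal actions of $(\Z/q)^r$, and so the equality case of \eqref{KZ}. The variety is birational either to a complete intersection of diagonal hypersurfaces of degree $q$, or to a fibration whose base and fibre are again extremal (Theorem \ref{RC}). By de Fernex's rigidity theorem [dF], it follows that
$$(\Z/q)^q\not\subset\mathrm{Cr}_{q-1}(\C)\qquad(q\ge4).$$
So the largest elementary abelian $p$-subgroups of $\mathrm{Cr}_{p-1}(\C)$ have rank $p-1$ for $p\ge5$, one less than \eqref{KZ} allows. We know of no earlier example with $n>3$ of a finite group which acts faithfully on a rationally connected $n$-fold but on no rational one.

We then turn to Calabi--Yau manifolds of dimension $q-2$. If $(\Z/q)^{q-1}$ acts faithfully on such a manifold, and acts on the volume form by a character of order $q$, then the manifold is isomorphic to $F_q^{q-2}$ (Theorem \ref{CY}). For instance, the Fermat quintic is the only Calabi--Yau threefold with a faithful action of $(\Z/5)^4$ which does not preserve the volume form. No assumption is made on the deformation type or on the Picard number.

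Our substitute for the lattice is the equivariant Euler characteristic, taken in the representation ring modulo $p$. The use of Euler characteristics and d\'evissage goes back to [ELW], and numerical fixed point theorems of a related kind appear in [Ha] and [KZ]. The computation in the group algebra is modelled on Olson's work on the Davenport constant [Ol]. The main point is that, in the extremal case, the first order term of the Euler characteristic can only come from divisors fixed by an element of order $q$. This forces the group to be generated by reflections on a terminal Fano model. An argument of the type used in [BMSZ] then identifies the quotient with a projective space. The Calabi--Yau case is reduced to this one by the inductive structure of Fermat varieties, due to Shioda and Katsura [SK].

The method needs $q$ to be a prime power, and it does not treat volume preserving actions on Calabi--Yau manifolds. We also do not know whether equality in \eqref{KZ} can hold on a rational variety when $p\ge5$ and $n>p-1$.

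\section{Euler characteristics of abelian $p$-group actions}

The aim of this section is the estimate in Proposition \ref{est}. We begin with some notation.

Let $G\simeq\bigoplus_{i=1}^r\Z/d_i$ be a finite abelian $p$-group with character group $\widehat G$. Following [Lo3], we put
$$c(G)=\sum_{i=1}^r(1-1/d_i).$$

\begin{lemma}\label{sub}
For $H\subset G$ we have $c(G)\le c(H)+c(G/H)$. If equality holds, then $H$ is a direct summand.
\end{lemma}

\begin{proof}
Checking on cyclic groups, one finds
$$c(G)=(1-1/p)^2\sum_{k\ge1}p^{1-k}\log_p|G[p^k]|,$$
where $G[p^k]$ is the $p^k$-torsion. The inequality follows from the exact sequences $0\to H[p^k]\to G[p^k]\to(G/H)[p^k]$. In case of equality the last map is onto for all $k$. Then a basis of $G/H$ lifts to elements of the same orders.
\end{proof}

Let $\Lambda_G=\mathbf F_p[\widehat G]$ be the representation ring modulo $p$. It is a local ring, and its maximal ideal $\m$ consists of the virtual representations of dimension divisible by $p$. Choose a basis $\psi_1,\dots,\psi_r$ of $\widehat G$ with orders $d_i$, and put $t_i=1-\psi_i$. Then
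$$\Lambda_G=\mathbf F_p[t_1,\dots,t_r]/(t_1^{d_1},\dots,t_r^{d_r}).$$
Give $t_i$ the weight $1/d_i$. Let $v(x)$ be the least weight of a monomial occurring in $x$, with $v(0)=\infty$. Clearly $v(xy)\ge v(x)+v(y)$.

Since $1-\psi_i^{p^a}=t_i^{p^a}$, we have $v(1-\varphi)\ge1/\mathrm{ord}(\varphi)$ for each character $\varphi$. Therefore, for a quotient $G'$ of $G$, the inclusion $\Lambda_{G'}\subset\Lambda_G$ does not decrease $v$, whatever bases are chosen. In particular $v$ is independent of the basis. For $G=(\Z/q)^r$, the number $qv(x)$ is the $\m$-adic order of $x$. The only elements killed by all $t_i$ are the multiples of $\prod t_i^{d_i-1}$. This monomial is the class of the regular representation, and its weight is $c(G)$.

By a \emph{$G$-variety} we mean a reduced projective scheme $Z$ with an action of $G$ which is transitive on the irreducible components. The kernel $H_Z$ of the action is the \emph{inertia group} of $Z$. As $G$ is abelian, an element which acts trivially on one component lies in $H_Z$. So the ring $\C(Z)$ of rational functions is a Galois algebra over the field $\C(Z)^G$, with group $G/H_Z$. In particular every character $\psi$ of $G/H_Z$ is the weight of an invertible semi-invariant $f_\psi\in\C(Z)$.

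For a coherent $G$-sheaf $\mathcal F$ we write $\chi(\mathcal F)=\sum(-1)^iH^i(\mathcal F)\in\Lambda_G$. For a $G$-variety $Z$ with equivariant resolution $\widetilde Z$, we put
$$\chi[Z]=\chi(\OO_{\widetilde Z}).$$
This is an equivariant birational invariant. It equals $\chi(\OO_Z)$ if $Z$ has rational singularities.

\begin{lemma}\label{dev}
Let $\mathcal F$ be a coherent $G$-sheaf on a projective scheme. Then $\chi(\mathcal F)=\sum\varepsilon_Z\chi[Z]$ with $\varepsilon_Z\in\Lambda_G$, where $Z$ runs over finitely many $G$-subvarieties of the support of $\mathcal F$. If $Z$ consists of irreducible components of the support, and $\mathcal F$ has length $\ell$ at their generic points, then we may take $\varepsilon_Z\equiv\ell \pmod{\m}$.
\end{lemma}

\begin{proof}
We use noetherian induction on the support. After filtering $\mathcal F$, we may assume that it is a module on a $G$-variety $Z$. Decompose it under $H_Z$, and extend the characters which occur to $G$. By Hilbert's Theorem 90, $\mathcal F$ is generically a direct sum of $\ell$ sheaves of the form $\OO_Z\otimes\psi$. Let $\rho:\widetilde Z\to Z$ be a resolution. In the Grothendieck group, $\mathcal F$ differs from the sum of the corresponding classes $R\rho_*\OO_{\widetilde Z}\otimes\psi$ by sheaves with smaller support.
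\end{proof}

Let $X$ be a smooth $G$-variety with faithful action, let $\psi\in\widehat G$, and write $\dv f_\psi=D_0-D_\infty$. Multiplication by $f_\psi$ identifies $\OO(-D_\infty)\otimes\psi$ with $\OO(-D_0)$. Hence
\begin{equation}\label{rel}
(1-\psi)\chi[X]=\chi(\OO_{D_0})-\psi\chi(\OO_{D_\infty})=\sum_{Z\subsetneq X}\varepsilon_Z\chi[Z].
\end{equation}

\begin{proposition}\label{est}
Every $G$-variety $X$ satisfies $v(\chi[X])\ge c(G/H_X)-\dim X$.
\end{proposition}

\begin{proof}
We argue by induction on $n=\dim X$, for all $G$ at once. We may assume that $X$ is smooth and that the action is faithful. If $n=0$, then $\chi[X]$ is the regular representation and we are done. Let $n>0$.

First consider the case $G=(\Z/q)^r$. The inertia group of a $G$-subvariety $Z$ of codimension $j>0$ acts faithfully on the normal space at a general point. So it has rank at most $j$, and $c(H_Z)\le j(1-1/q)$. By induction and Lemma \ref{sub},
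$$v(\chi[Z])\ge c(G)-n+j/q.$$
Then \eqref{rel} gives $v(t_i\chi[X])\ge c(G)-n+1/q$ for all $i$. If $v(\chi[X])<c(G)-n$, the lowest homogeneous part of $\chi[X]$ would be killed by all $t_i$. It would then have weight $c(G)$, a contradiction.

Next consider an arbitrary $G$. Let $q$ be its exponent and put $e_i=q/d_i$. The algebra
$$\C(X)[y_1,\dots,y_r]/(y_i^{e_i}-f_{\psi_i})=\C(X)^G[y_1,\dots,y_r]/(y_i^q-f_{\psi_i}^{d_i})$$
is Galois over $\C(X)^G$ with group $\Gamma=(\Z/q)^r$. The weights $\varphi_i$ of the $y_i$ form a basis of $\widehat\Gamma$, and $\varphi_i^{e_i}=\psi_i$. Let $X'$ be a smooth $\Gamma$-variety with this ring of functions. Its quotient by $\ker(\Gamma\to G)$ has rational singularities and is birational to $X$. So $\chi[X]=T\chi[X']$, where $T:\Lambda_\Gamma\to\Lambda_G$ deletes the characters not in $\widehat G$.

Put $s_i=1-\varphi_i$. The map $T$ is $\Lambda_G$-linear and $s_i^{e_i}=t_i$. Thus
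$$T\Big(\prod s_i^{a_ie_i+b_i}\Big)=\prod t_i^{a_i}\qquad(0\le b_i<e_i).$$
So $T$ lowers $v$ by at most $\sum(e_i-1)/q=c(\Gamma)-c(G)$. The result follows from the first case applied to $X'$.
\end{proof}

We shall mostly use this in the following form. If $G$ acts faithfully on $X$ and $Z\subset X$ is a $G$-subvariety of codimension $j$, then by Lemma \ref{sub}
\begin{equation}\label{def}
v(\chi[Z])\ge\big(c(G)-\dim X\big)+\big(j-c(H_Z)\big).
\end{equation}

We close this section with two consequences. For elementary abelian groups acting on rationally connected varieties, the first one is \eqref{KZ}.

\begin{corollary}\label{bound}
If $G$ acts faithfully on an irreducible smooth projective variety $X$, and $\sum(-1)^ih^i(\OO_X)$ is prime to $p$, then $c(G)\le\dim X$.
\end{corollary}

\begin{proof}
The assumption means that $v(\chi[X])=0$.
\end{proof}

\begin{lemma}\label{fib}
Let $G=(\Z/q)^r$ act faithfully on a normal irreducible projective variety $X$ with $\dim X=c(G)$. Let $X\to B$ be an equivariant surjection with connected fibres, and let $K$ be the kernel of the action on $B$. Assume that smooth models of $B$ and of a general fibre $F$ have no holomorphic forms of positive degree. Then $K\simeq(\Z/q)^{k'q}$ and $G/K\simeq(\Z/q)^{k''q}$, where $\dim F=k'(q-1)$ and $\dim B=k''(q-1)$ with integers $k',k''$.
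\end{lemma}

\begin{proof}
The group $K$ acts faithfully on $F$. By Lemma \ref{sub} and Corollary \ref{bound},
$$\dim X=c(G)\le c(K)+c(G/K)\le\dim F+\dim B.$$
So all inequalities are equalities, and $K$ and $G/K$ are free $\Z/q$-modules. Their ranks are divisible by $q$, because $c(K)$ and $c(G/K)$ are integers.
\end{proof}

\section{Inertia groups on terminal varieties}

The minimal model program leads to singular varieties, where the rank of an inertia group may exceed the codimension. In this section we show that the last term of \eqref{def} is still under control.

\begin{proposition}\label{loc}
Let $(X,\Delta)$ be a projective klt pair with a faithful action of an abelian $p$-group $G$. Let $Z\subset X$ be a $G$-subvariety of codimension $j\ge1$.
\begin{enumerate}
\item We have $c(H_Z)<j$.
\item If $\Delta=0$, $X$ is terminal, $j\ge2$ and $G$ is killed by $q$, then $c(H_Z)\le j-2/q$.
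\end{enumerate}
\end{proposition}

\begin{proof}
Put $H=H_Z$. If $j=1$, then $H$ is cyclic and (1) is clear. Let $j\ge2$. Cut $X$ by the pull-backs of $\dim Z$ general very ample divisors of $X/H$. We obtain a klt pair $(V,\Delta_V)$ of dimension $j$, on which $H$ acts faithfully and fixes a point $x$. In case (2), $V$ is terminal [KM, Lemma 5.17].

Apply [Xu, Lemma 1] to the quotient pair on $V/H$, and pull back by [LX, Lemma 2.13]. This gives an equivariant plt blow-up of $x$, that is, a projective birational $H$-morphism $f:V'\to V$ with the following properties. It is an isomorphism outside $x$; the fibre $E=f^{-1}(x)$ is a prime $\mathbf Q$-Cartier divisor; the pair $(V',f_*^{-1}\Delta_V+E)$ is plt; and both $-E$ and $-(K_{V'}+f_*^{-1}\Delta_V+E)$ are $f$-ample.

By adjunction, $E$ with its different is a klt log Fano pair. So $E$ has rational singularities and $H^i(\OO_E)=0$ for $i>0$. The inertia group $C\subset H$ of $E$ is cyclic, and Corollary \ref{bound} gives
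$$c(H/C)\le j-1.$$
As $c(C)<1$, assertion (1) follows from Lemma \ref{sub}.

Let us prove (2). We have $c(C)\le1-1/q$, and $c(H/C)$ is a multiple of $1/q$. So it suffices to exclude $c(H/C)=\dim E$.

Assume this equality. Apply (1) and \eqref{def} to the action of $H/C$ on the klt pair $E$. We see that $\chi[Z']\in\m$ for every $H$-subvariety $Z'\subsetneq E$. The $H$-sheaf $\mathcal F=\OO_{V'}(E)/\OO_{V'}$ is supported on $E$ and has generic length one. By Lemma \ref{dev},
$$\chi(\mathcal F)\equiv\chi[E]=1\pmod\m.$$

On the other hand, $K_{V'}=f^*K_V+aE$ with $a>0$, since $V$ is terminal. Take $0<\epsilon<\min(a,1)$. The pair $(V',(1-\epsilon)E)$ is klt. For $N=0$ and for $N=E$, the divisor $N-K_{V'}-(1-\epsilon)E$ is $f$-ample. By the Kawamata--Viehweg theorem [KMM, Theorem 1-2-5], $R^if_*\OO(N)=0$ for $i>0$. Also $f_*\OO(E)=f_*\OO=\OO_V$. Hence $\mathcal F$ has no cohomology at all, a contradiction.
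\end{proof}

\section{Uniqueness of the rationally connected variety admitting a $(\Z/q)^q$-action}

Our main results in this section are Theorem \ref{RC} and Corollary \ref{Cr}.

Recall that a finite group of birational maps acts biregularly on some smooth projective model. If the canonical class of this model is not pseudo-effective, the equivariant minimal model program ([BCHM], [Pr2]) ends with a \emph{$G$-Mori fibre space} $X\to B$. Here $X$ is terminal, its invariant Weil divisors are $\mathbf Q$-Cartier, $\dim B<\dim X$, the invariant relative Picard number is one, and $-K_X$ is relatively ample.

\begin{theorem}\label{RC}
Let $G=(\Z/q)^r$ act faithfully on a rationally connected variety of dimension $n\ge1$. Then $r(q-1)\le qn$. Assume that equality holds, so that $r=kq$ and $n=k(q-1)$ for some $k$. Let $X\to B$ be any $G$-Mori fibre space birational to the given variety.
\begin{enumerate}
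\item If $B$ is a point, then $X$ is isomorphic to a complete intersection
$$\sum_{i=0}^r\lambda_{li}x_i^q=0\qquad(1\le l\le k)$$
in $\PP^r$, and $G$ acts as the diagonal group $\mu_q^{r+1}/\mu_q$.
\item If $\dim B>0$, then $k=k'+k''$ with $k',k''\ge1$, where $(\Z/q)^{k'q}$ acts faithfully on a general fibre, of dimension $k'(q-1)$, and $G$ acts on $B$ through a faithful action of $(\Z/q)^{k''q}$.
\item If $k=1$, then $B$ is a point and $X\simeq F_q^{q-1}$.
\end{enumerate}
\end{theorem}

Conversely, for general $\lambda_{li}$ the variety in (1) is a smooth Fano variety with such an action. Case (2) occurs for products.

\begin{proof}
The inequality is Corollary \ref{bound}, and (2) is Lemma \ref{fib}. In particular $B$ is a point if $k=1$. From now on $B$ is a point, so $X$ is a terminal Fano variety, $\chi(\OO_X)=1$ and $c(G)=n$.

Let $\pi:X\to Y=X/G$ be the quotient. We call the $G$-subvarieties $D$ of codimension one \emph{$G$-prime divisors}, and we put $m_D=|H_D|$ and $\overline D=\pi(D)$. Thus $\pi^*\overline D=m_DD$. Set
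$$\Cl_G=\operatorname{Div}(X)^G/\{\dv f\mid f\in\C(Y)^*\}.$$
A class $L\in\Cl_G$ defines a $G$-sheaf $\OO(L)\subset\C(X)$ up to isomorphism. We regard $\Cl(Y)$ as a subgroup by $\pi^*$, so that
\begin{equation}\label{coker}
\Cl_G/\Cl(Y)=\bigoplus_D\Z/m_D.
\end{equation}
We also regard $\widehat G$ as a subgroup, by $\psi\mapsto-\dv f_\psi$. The sheaf of this class is $\OO_X\otimes\psi$. The class
\begin{equation}\label{hur}
K_X=\pi^*K_Y+\sum(m_D-1)D
\end{equation}
gives $\omega_X$ with its natural action. Every $L\in\Cl_G$ is numerically equal to $-(\deg L)K_X$ for some rational number $\deg L$.

Let $D_0,\dots,D_s$ be the $G$-prime divisors with $m_D=q$. So far this list could be empty. We identify $\m/\m^2$ with $\widehat G/\widehat G^p$ by $\psi-1\leftrightarrow\psi$.

\begin{claim}\label{delta}
We have $\chi(\OO(L))\equiv1\pmod\m$ for all $L\in\Cl_G$. The map
$$\delta:\Cl_G\longrightarrow\m/\m^2,\qquad L\mapsto\chi(\OO(L))-1,$$
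is a homomorphism. It kills $K_X$ and every $G$-prime divisor other than the $D_i$, and it is the natural surjection on $\widehat G$.
\end{claim}

\begin{proof}
By \eqref{def} and Proposition \ref{loc}(2), $\chi[Z]\in\m^2$ whenever $Z$ has codimension at least two. For a $G$-prime divisor, \eqref{def} gives $v(\chi[D])\ge1/m_D$. So $\chi[D]\in\m$, and $\chi[D]\in\m^2$ unless $m_D=q$.

Let $L=\sum b_DD$. Apply Lemma \ref{dev} to the quotients of $\OO(L)$ and of $\OO_X$ by their intersection. We obtain
$$\chi(\OO(L))\equiv1+\sum_ib_{D_i}\chi[D_i]\pmod{\m^2}.$$
Moreover $\chi(\OO_X\otimes\psi)=\psi$. Finally $\chi(\omega_X)=(-1)^n$ by Serre duality. This is $1$ in $\Lambda_G$, since $n$ is even when $p$ is odd.
\end{proof}

\begin{claim}\label{index}
We have $\Cl_G=\Z K_X\oplus\widehat G$, and there is a $G$-prime divisor of degree $1$.
\end{claim}

\begin{proof}
If $\deg L>-1$, then $L-K_X$ is ample and $\OO(L)$ has no higher cohomology. By Claim \ref{delta}, $h^0(\OO(L))\equiv1\pmod p$. So $\OO(L)$ has a non-zero semi-invariant section. It follows that $\deg L\ge0$, and that $L\in\widehat G$ if $\deg L=0$. Since no degree lies in the interval $(-1,0)$, all degrees are integers. This gives the decomposition. A semi-invariant section of $\OO(-K_X)$ has a divisor of degree $1$, which must be $G$-prime.
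\end{proof}

\begin{claim}\label{refl}
We have $s=r$, and $m_D=1$ for all $D$ other than $D_0,\dots,D_r$. The group $\Cl(Y)$ is infinite cyclic, with a generator $H$ of degree $q$. One of the $D_i$ has degree $1$.
\end{claim}

\begin{proof}
By Claim \ref{delta}, the $\delta(D_i)$ span the $r$-dimensional $\mathbf F_p$-space $\m/\m^2$, and $\delta$ kills $\Cl(Y)$. Applying $\delta$ to \eqref{hur}, we get the relation $\sum\delta(D_i)=0$. Hence $s\ge r$.

Suppose that $\Cl(Y)$ has torsion. By Claim \ref{index}, it contains a character of order $p$. Write this character as $\varphi^{q/p}$, where $\varphi\notin\widehat G^p$, and represent $\varphi$ by a divisor $\sum b_DD$. By \eqref{coker}, $q$ divides $(q/p)b_{D_i}$ for each $i$. So $p$ divides each $b_{D_i}$ and $\delta(\varphi)=0$, a contradiction.

Thus $\Cl(Y)$ is generated by a class $H$ of some degree $N>0$. Its index in $\Cl_G$ is $Nq^r$. By \eqref{coker},
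$$Nq^r=\prod_Dm_D\ge q^{s+1}\ge q^{r+1}.$$
Let $D'$ be a $G$-prime divisor of degree $1$. As $m_{D'}D'\in\Cl(Y)$, we have $N\le m_{D'}\le q$. So all these inequalities are equalities.
\end{proof}

Put $a_i=\deg D_i$ and $\Delta=(1-1/q)\sum_{i=0}^r\overline D_i$. Then $\overline D_i\sim a_iH$. Since $K_X=\pi^*(K_Y+\Delta)$, the pair $(Y,\Delta)$ is klt and $-(K_Y+\Delta)\sim_{\mathbf Q}H/q$. Consider
$$S=\bigoplus_{m\ge0}H^0(Y,\OO(mH)),\qquad V=\operatorname{Spec}S,$$
and let $u_i\in S_{a_i}$ be an equation of $\overline D_i$. The pair
$$(V,\Delta_V),\qquad\Delta_V=(1-1/q)\sum\dv u_i,$$
is klt. Indeed, the usual cone over a klt log Fano pair, taken with a very ample multiple of $H$, is klt [Ko, Lemma 3.1]. The variety $V$ is a finite cover of this cone which is \'etale in codimension one.

\begin{claim}\label{poly}
The ring $S$ is a polynomial ring.
\end{claim}

\begin{proof}
Let $\mathfrak n$ be the ideal of the vertex. All $u_i$ lie in $\mathfrak n$. So $(V,\mathfrak n^\gamma)$ is klt, where
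$$\gamma=(r+1)(1-1/q)=n+1-1/q>n.$$
Let $V_1$ be the divisor of a general linear combination of generators of $\mathfrak n$. By Bertini's theorem on a log resolution of $\mathfrak n$, the pair $(V,V_1+\mathfrak n^{\gamma-1})$ is plt. By adjunction, $V_1$ is normal and $(V_1,\mathfrak n^{\gamma-1})$ is klt. After $n$ such steps we reach a normal curve, cut out near the vertex by $n$ elements of $\mathfrak n$. Hence $V$ is smooth at the vertex, and the graded ring $S$ is a polynomial ring.
\end{proof}

Write $S=\C[y_0,\dots,y_n]$ with weights $w_0\le\cdots\le w_n$. Since some $a_i$ is $1$, we have $w_0=1$. No $n$ of the weights have a common factor $e>1$. Otherwise the remaining variable would divide $S_m$ whenever $e\nmid m$, whereas $|mH|$ has no fixed component for large $m$. So $Y$ is a well-formed weighted projective space and $-K_Y\sim(\sum w_j)H$. Therefore
\begin{equation}\label{wt}
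\sum w_j-(1-1/q)\sum a_i=1/q.
\end{equation}
We shall use the following elementary fact: if a linear subspace of codimension $j$ in $V$ lies in $\ell$ of the divisors $\dv u_i$, then its blow-up has log discrepancy at most $j-\ell(1-1/q)$ for $(V,\Delta_V)$.

\begin{claim}\label{one}
All $w_j$ and all $a_i$ are equal to $1$.
\end{claim}

\begin{proof}
For an integer $t\ge0$, put
$$\lambda(t)=\#\{j\mid w_j\le t\}-(1-1/q)\,\#\{i\mid a_i\le t\}\in\tfrac1q\Z.$$
Let $L_t\subset V$ be the subspace where all variables of weight at most $t$ vanish. Every $u_i$ with $a_i\le t$ vanishes on $L_t$. As the pair is klt, $\lambda(t)\ge1/q$ for $t\ge1$. Also $\lambda(0)=0$, and $\lambda(t)=1/q$ for large $t$. Now \eqref{wt} can be rewritten as
$$\sum_{t\ge0}\big(1/q-\lambda(t)\big)=1/q.$$
Hence $\lambda(t)=1/q$ for all $t\ge1$. Taking $t=w_n$, we get $a_i\le w_n$ for all $i$.

Assume that $w_n>1$, and take $t=w_n-1$. By well-formedness, $L_t$ has codimension at least two. It meets the slice $\{y_n=1\}\simeq\mathbf A^n$. This slice covers an open subset of $Y$ by a finite map which is \'etale in codimension one. Blowing up $L_t$ in the slice gives an exceptional divisor of log discrepancy at most $\lambda(t)=1/q$.

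Under a finite crepant map, log discrepancies are multiplied by ramification indices [KM, proof of Proposition 5.20]. So there is an exceptional divisor over $(Y,\Delta)$ of log discrepancy at most $1/q$. A divisor over $X$ above it has ramification index at most $q$, because this index is the order of a cyclic subgroup of $G$. It is therefore an exceptional divisor of log discrepancy at most $1$. This is impossible, as $X$ is terminal.
\end{proof}

We can now finish the proof of Theorem \ref{RC}. We have $Y=\PP^n$, and $\pi$ is branched exactly along the $r+1$ distinct hyperplanes $u_i=0$. By Kummer theory, $\C(X)$ is contained in the field generated over $\C(Y)$ by the $q$-th roots of $u_1/u_0,\dots,u_r/u_0$. Since $|G|=q^r$, the two fields are equal.

The $u_i$ span $S_1$, since otherwise their common zero locus in $V$ would violate the klt property. So they satisfy exactly $r-n=k$ independent relations $\sum_i\lambda_{li}u_i=0$. Let $X'\subset\PP^r$ be the complete intersection $\sum_i\lambda_{li}x_i^q=0$. The map $u_i=x_i^q$ makes it a finite cover of $Y$, with ring of functions $\C(X)$. It is smooth over the complement of the pairwise intersections of the hyperplanes, so it is normal. Hence $X\simeq X'$, and $G$ is the diagonal group. This proves (1).

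Let $k=1$, and let $\ell$ be the number of non-zero coefficients in the unique relation. The corresponding $u_i$ vanish on a subspace of codimension $\ell-1$. Thus $\ell-1-\ell(1-1/q)>0$, that is, $\ell>q$. So all $q+1$ coefficients are non-zero, and $X\simeq F_q^{q-1}$ after rescaling. This proves (3).
\end{proof}

\begin{corollary}\label{Cr}
Let $q\ge4$.
\begin{enumerate}
\item The group $(\Z/q)^q$ is not isomorphic to a subgroup of $\mathrm{Cr}_{q-1}(\C)$.
\item For a prime $p\ge5$, the group $(\Z/p)^r$ embeds in $\mathrm{Cr}_{p-1}(\C)$ if and only if $r\le p-1$.
\item If $X$ is rationally connected of dimension $q-1$ and $\operatorname{Bir}(X)$ contains $(\Z/q)^q$, then $\operatorname{Bir}(X)\simeq(\Z/q)^q\rtimes S_{q+1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By [dF], a smooth hypersurface of degree $q\ge4$ in $\PP^q$ is birationally superrigid. In particular it is not rational, and its birational self-maps are automorphisms. The automorphism group of $F_q^{q-1}$ is $(\Z/q)^q\rtimes S_{q+1}$ ([MM], [Kg]). So (1) and (3) follow from Theorem \ref{RC}(3). Assertion (2) follows from (1), since $(\Z/p)^{p-1}$ lies in the standard torus.
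\end{proof}

\section{Uniqueness of the Calabi--Yau manifold admitting a $(\Z/q)^{q-1}$-action}

By a \emph{Calabi--Yau manifold} we mean a smooth projective variety $X$ of dimension $m$ with trivial canonical bundle and with $H^i(X,\OO_X)=0$ for $0<i<m$. A finite group acting on $X$ acts on the volume form $\omega_X$ by a character $\theta$. As in [KOZ], we call the order of $\theta$ the \emph{transcendental value} of the action.

If $(\Z/q)^r$ acts faithfully with transcendental value $q$, then $\chi[X]=1+(-1)^m\theta^{-1}$ has $v\le1/q$. So Proposition \ref{est} gives $r(q-1)\le qm+1$. In dimension $m=q-2$ this means $r\le q-1$. We show that the bound is attained only once.

\begin{theorem}\label{CY}
Let $q\ge3$. Let $X$ be a Calabi--Yau manifold of dimension $q-2$ with a faithful action of $G=(\Z/q)^{q-1}$ of transcendental value $q$. Then there is an isomorphism $X\simeq F_q^{q-2}$ which carries $G$ to the diagonal group.
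\end{theorem}

\begin{proof}
We first find a reflection, and then use it to construct a variety to which Theorem \ref{RC} applies.

\begin{lemma}\label{exrefl}
There is a $G$-prime divisor $D\subset X$ whose inertia group has order $q$.
\end{lemma}

\begin{proof}
We have $c(G)-\dim X=1/q$. The dimension is odd when $p$ is odd, so $\chi[X]=1-\theta^{-1}$. This element lies in $\m$ but not in $\m^2$. Its linear part is not killed by all $t_i$, since $(q-1)^2>1$. Hence $(1-\psi)\chi[X]\notin\m^3$ for some character $\psi$. By \eqref{rel}, there is a $G$-subvariety $Z\subsetneq X$ with $v(\chi[Z])\le2/q$.

If $Z$ has codimension $j$, then \eqref{def} gives $j-c(H_Z)\le1/q$. As $X$ is smooth, $H_Z$ has rank at most $j$. This forces $j=1$ and $|H_Z|=q$.
\end{proof}

Fix a primitive $q$-th root of unity $\zeta$. Let $g$ be the generator of $H_D$ which acts on the conormal bundle of $D$ by $\zeta$. Then $D$ is smooth, being a union of components of the fixed locus of $g$, and $g^*\omega_X=\zeta\omega_X$.

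Let $C=\{x^q+y^q+z^q=0\}$ be the Fermat curve, with diagonal group $A\simeq(\Z/q)^2$. Let $h\in A$ multiply $x$ by $\zeta$. It fixes the $q$ points of $\Gamma=C\cap\{x=0\}$, and $\langle h\rangle$ acts freely elsewhere. Put
$$M=\langle(g,h)\rangle\subset G\times A,\qquad G^+=(G\times A)/M\simeq(\Z/q)^q.$$
Let $W\to X\times C$ be the blow-up of $D\times\Gamma$, and let $X^+$ be a $G^+$-equivariant resolution of $W/M$. Then $\dim X^+=q-1$, and $G^+$ acts faithfully on $X^+$.

\begin{lemma}\label{plus}
The variety $X^+$ has no holomorphic forms of positive degree, and $K_{X^+}$ is not pseudo-effective.
\end{lemma}

\begin{proof}
In the chart $z=1$, the forms $x^ay^b\,dx/y^{q-1}$ with $a+b\le q-3$ are a basis of $H^0(K_C)$. So the eigenvalues of $h$ on this space are $\zeta,\dots,\zeta^{q-2}$. On $\omega_X\otimes H^0(K_C)$, the element $(g,h)$ has eigenvalues $\zeta^2,\dots,\zeta^{q-1}$. Hence $X\times C$ has no $M$-invariant holomorphic form of positive degree. This gives the first assertion.

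The element $(g,h)$ acts on the normal bundle of $D\times\Gamma$ by a scalar. So it fixes the exceptional divisor $E\subset W$ pointwise. Let $\Gamma'$ be the strict transform of $X\times\Gamma$. Since $K_C\sim(q-3)\Gamma$, we have
$$K_W\sim(q-3)(\Gamma'+E)+E.$$
By the Hurwitz formula, the pull-back of $K_{W/M}$ to $W$ is $N-R$, where $R$ is effective and
$$N=K_W-(q-1)E\sim(q-3)\Gamma'-E.$$
It suffices to show that $N$ is not pseudo-effective.

Let $T\subset X$ be a very general complete intersection curve of very ample divisors, with $T=X$ if $q=3$. It meets $D$ transversally in $e>0$ points. Let $\Sigma\subset W$ be the strict transform of $T\times C$. These surfaces sweep out $W$, so it is enough to show that $N|_\Sigma$ is not pseudo-effective.

The divisor $\Gamma'|_\Sigma$ consists of $q$ disjoint curves $T_1,\dots,T_q$ of self-intersection $-e$. Take an ample class $P_0$ on $\Sigma$ and put
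$$P=P_0+\frac1e\sum_i(P_0\cdot T_i)\,T_i.$$
Then $P\cdot T_i=0$ for all $i$, and $P$ is positive on every other curve. So $P$ is nef, and $P\cdot N|_\Sigma=-P\cdot E|_\Sigma<0$.
\end{proof}

We return to the proof of Theorem \ref{CY}. By Lemma \ref{plus}, $X^+$ is birational to a $G^+$-Mori fibre space, and Lemma \ref{fib} applies to it. The dimension of the base is less than $q-1$ and is divisible by $q-1$, so the base is a point. Thus $X^+$ is rationally connected. By Theorem \ref{RC}(3), it is birational to $F_q^{q-1}$, and $G^+$ corresponds to the diagonal group.

The $q$ points of $C\cap\{y=0\}$ form one free orbit of $\langle h\rangle$. So the image of $X\times(C\cap\{y=0\})$ in $(X\times C)/M$ is a prime divisor, $G$-equivariantly isomorphic to $X$. It is fixed pointwise by the non-trivial element of $G^+$ which multiplies $y$ by $\zeta$.

A divisor which is exceptional over a smooth variety is ruled, and $X$ is not ruled. So our divisor corresponds birationally to a prime divisor on $F_q^{q-1}$. The latter is fixed pointwise by a non-trivial diagonal element, and is therefore a coordinate hyperplane section. Hence $X$ is birational to $F_q^{q-2}$. The group $G$ acts faithfully on it by diagonal transformations, and by comparing orders we see that it is the full diagonal group.

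If $q\le4$, this birational map is an isomorphism by the uniqueness of minimal models of curves and surfaces. If $q\ge5$, it is an isomorphism in codimension one, since both canonical bundles are trivial. As $\operatorname{Pic}F_q^{q-2}=\Z$, it takes an ample class to an ample class. So it is again an isomorphism.
\end{proof}

\begin{remark}
For $q\ge5$, it follows from [MM] and [Kg] that the manifold in Theorem \ref{CY} has $\operatorname{Aut}(X)=(\Z/q)^{q-1}\rtimes S_q$. So $G$ has a unique maximal extension among groups acting on Calabi--Yau manifolds of dimension $q-2$ with the given transcendental value. This is the analogue of the role played by $A_6.\mu_4$ in [KOZ]. For $q=4$, the theorem gives a characterization of the Fermat quartic surface which does not use the Torelli theorem; compare [Og] and [BH].
\end{remark}

\begin{thebibliography}{BCHM}

\bibitem[Be]{Be} A. Beauville, \emph{$p$-elementary subgroups of the Cremona group}, J. Algebra 314 (2007).

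\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BH]{BH} S. Brandhorst and T. Hofmann, \emph{Finite subgroups of automorphisms of K3 surfaces}, arXiv:2112.07715.

\bibitem[BMSZ]{BMSZ} M. Brown, J. McKernan, R. Svaldi and H. Zong, \emph{A geometric characterization of toric varieties}, Duke Math. J. 167 (2018).

\bibitem[dF]{dF} T. de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. 192 (2013); erratum, ibid. 203 (2016).

\bibitem[ELW]{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. 24 (2015).

\bibitem[Ha]{Ha} O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. 155 (2019).

\bibitem[KMM]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).

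\bibitem[KOZ]{KOZ} J. Keum, K. Oguiso and D.-Q. Zhang, \emph{The alternating group of degree 6 in the geometry of the Leech lattice and K3 surfaces}, Proc. London Math. Soc. 90 (2005).

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KZ]{KZ} J. Koll\'ar and Z. Zhuang, \emph{Essential dimension of isogenies}, preprint, 2024.

\bibitem[Kn]{Kn} S. Kondo, \emph{The maximum order of finite groups of automorphisms of K3 surfaces}, Amer. J. Math. 121 (1999).

\bibitem[Kg]{Kg} A. Kontogeorgis, \emph{Automorphisms of Fermat-like varieties}, Manuscripta Math. 107 (2002).

\bibitem[LX]{LX} C. Li and C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Lo1]{Lo1} K. Loginov, \emph{Finite abelian groups acting on rationally connected threefolds I: groups of product type}, arXiv:2408.11645.

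\bibitem[Lo2]{Lo2} K. Loginov, \emph{Actions of $(\mathbb Z/4)^4$ on rationally connected threefolds}, arXiv:2607.23587.

\bibitem[Lo3]{Lo3} K. Loginov, \emph{Finite abelian groups acting on rationally connected threefolds III: classification}, arXiv:2611.28885.

\bibitem[LPZ]{LPZ} K. Loginov, A. Pinardin and Z. Zhang, \emph{Finite abelian groups acting on rationally connected threefolds II: groups of K3 type}, arXiv:2509.02531.

\bibitem[MM]{MM} H. Matsumura and P. Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1964).

\bibitem[Mu]{Mu} S. Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. 94 (1988).

\bibitem[Ni]{Ni} V. V. Nikulin, \emph{Finite automorphism groups of K\"ahler K3 surfaces}, Trans. Moscow Math. Soc. 38 (1980).

\bibitem[Og]{Og} K. Oguiso, \emph{A characterization of the Fermat quartic K3 surface by means of finite symmetries}, Compos. Math. 141 (2005).

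\bibitem[OY]{OY} K. Oguiso and X. Yu, \emph{Automorphism groups of smooth quintic threefolds}, Asian J. Math. 23 (2019).

\bibitem[OZ]{OZ} K. Oguiso and D.-Q. Zhang, \emph{The simple group of order 168 and K3 surfaces}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[Ol]{Ol} J. E. Olson, \emph{A combinatorial problem on finite abelian groups I}, J. Number Theory 1 (1969).

\bibitem[Pr1]{Pr1} Yu. Prokhorov, \emph{$p$-elementary subgroups of the Cremona group of rank 3}, in Classification of algebraic varieties, Eur. Math. Soc., 2011.

\bibitem[Pr2]{Pr2} Yu. Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys 76 (2021).

\bibitem[SK]{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[Xu]{Xu} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).

\end{thebibliography}

\end{document}
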